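# Stripe order in the Ising model with competing short and long-range interactions at all subcritical temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add a weak repulsion of large range to the nearest-neighbor Ising ferromagnet on $\mathbb Z^2$. At every temperature below the Ising critical temperature, and for repulsions above an explicit threshold, we prove that every ergodic Gibbs state is striped. The stripe width is explicit and one orientation dominates the whole plane, so the rotation symmetry of the lattice is broken. The result holds for an open set of repulsions that includes finite-range ones. It rests on an exact solution of the coarse-grained variational problem in dimensions $d\le3$. In particular, lamellae minimize the symmetric sharp-interface Ohta–Kawasaki energy.

## 1. Introduction

When a short-range attraction is opposed by a weak repulsion of much longer range, two phases that would otherwise separate form a pattern of mesoscopic size. Stripes of this origin occur in magnetic films, adsorbed monolayers and copolymer melts [26]. They appear at positive temperature and far above the lattice scale, which makes them a natural target for coarse-graining.

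Motivated by such systems, Katsoulakis, Plecháč, Rey-Bellet and Tsagkarogiannis [18] expanded the coarse-grained Hamiltonian of lattice models with both kinds of interaction. Their expansion requires a mixing condition on the short-range part, and phase transitions are among the problems they leave open. The patterns just described, however, form when the short-range part is in its coexistence region. In this paper we prove that they do form there, and we identify them.

In the coexistence region the natural coarse variable is a phase indicator $u=\pm1$. Its energy is
$$E(u)=\int_{\partial^*\{u=1\}}\tau(n)\,d\mathcal H^{d-1}+\int u\,(V*u),\tag{1.1}$$
where $\tau$ is the surface tension and $V$ is the repulsion. Two difficulties stand between (1.1) and a statement about Gibbs states:

(a) The minimizers of (1.1) must be found among all sets.

(b) The coarse-graining error is extensive, while the cost of a wall between two orientations is not. Information about minimizers therefore does not by itself give long-range order.

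Concerning (a), periodicity in one dimension was proved for related functionals by Müller [21] and by Giuliani, Lebowitz and Lieb [14]. In higher dimensions, stripes have been shown to be optimal for certain power-law and screened kernels in special parameter regimes, by Giuliani and Seiringer [15], Goldman and Runa [16], and Daneri and Runa [9]. For the Coulomb kernel, (1.1) is the sharp-interface Ohta–Kawasaki energy [22], and optimality of lamellae at equal volume fractions is a long-standing conjecture. The closest results I know are the uniform distribution of energy [4], local minimality [2], and minimality in thin domains [20].

Concerning (b), Gates and Penrose [13] found non-uniform states in the infinite-range limit. An orientationally ordered stripe phase was predicted for ferromagnetic films in [1], and nematic order has been proved for long hard rods [10]. I know of no earlier proof of stripe order at positive temperature for the Ising ferromagnet with a long-range repulsion in infinite volume.

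We resolve (a) in Theorem 3.1, for $d\le3$ and all positive mixtures of Coulomb and screened Coulomb kernels. The kernel is split into a positive short-range part and a positive definite remainder that vanishes on stripes. This is a linear programming bound in the spirit of Cohn and Kumar [8], with an auxiliary function of Beurling–Selberg type [27]. Comparing a nonlocal energy with the perimeter along lines is also the starting point of [9, 16].

We resolve (b) in Theorem 3.2, for $d=2$ and all subcritical temperatures. We decouple the short-range interaction by a decimation related to those of [18, 24]. We then prove a Peierls estimate by induction on the contour size, as in Pirogov–Sinai theory [25]. An entropy inequality replaces the cluster expansion.

The paper is organized as follows. Section 2 introduces the model and its coarse-grained energy. Section 3 describes the splitting and states the results. Section 4 gives examples, and Section 5 contains the proofs.

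## 2. The microscopic model and its coarse-grained energy

We consider spins $\sigma_x=\pm1$, $x\in\mathbb Z^2$, with formal Gibbs weight
$$\exp\Big(\beta\sum_{\langle x,y\rangle}\sigma_x\sigma_y-\sum_{x,y}J(x-y)\sigma_x\sigma_y\Big).\tag{2.1}$$
The *pure model* is the case $J=0$. We fix $\beta$ above its critical value $\beta_c$, and denote its two phases by $\mu^\pm$ and their magnetizations by $\pm m$.

### 2.1. Coarse variables

For a large length $L$, the *profile* of $\sigma$ is
$$\bar\sigma(x)=\sigma_{\lfloor Lx\rfloor}/m,\qquad x\in\mathbb R^2.$$
Profiles lie in the ball $\mathcal U$ of radius $1/m$ in $L^\infty(\mathbb R^2)$. We give $\mathcal U$ the weak-$*$ topology, in which it is compact. On a disc or square $W$ this topology is metrized by
$$\|u\|_W=\sup\Big\{\int ug:\ g\text{ is 1-Lipschitz and vanishes off }W\Big\}.$$

The repulsive kernels are mixtures of screened Coulomb kernels,
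$$\hat V(\xi)=\int\frac{\varrho(d\kappa)}{\kappa^2+|\xi|^2},\qquad\varrho\ge0.\tag{2.2}$$
The corresponding lattice interaction is
$$J_L(z)=\frac1{m^2L^3}\int_{[0,1]^2}\int_{[0,1]^2}V\Big(\frac{z+s-s'}L\Big)ds\,ds'.$$
Its energy equals $L\int\bar\sigma\,(V*\bar\sigma)$, which is of the same order as that of an interface of length $L$.

If $u=\pm1$ has bounded variation, $P_u$ denotes surface measure on its jump set and $n$ the unit normal. For open $W$ we put $\mathrm{Per}(u;W)=\int_W\tau(n)\,dP_u$. For all other $u$ we put $\mathrm{Per}(u;W)=\infty$. This functional is weak-$*$ lower semicontinuous.

### 2.2. Known properties of the pure model

We use three results.

**(I1)** Every Gibbs state of the pure model is a mixture of $\mu^\pm$ [3]. By the large deviation bounds of [12, 23], this has the following consequence. Let $g$ be a local function with $\mu^\pm(g)<b$. Average $g$ over the translates by a fixed sublattice $r\mathbb Z^2$ in a square of side $L$. This average exceeds $b$ with probability at most $e^{-cL^2}$ for large $L$, uniformly in the boundary condition.

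**(I2)** The surface tension $\tau$, with $\beta$ included, is the support function of
$$\{x:\cosh x_1+\cosh x_2\le\cosh^22\beta/\sinh2\beta\},$$
see [5]. It is therefore smooth away from $0$. We have $\cosh x_1+\cosh x_2\le1+\cosh|x|$, with equality only on the axes. Hence the minimum $\tau_0=2\beta+\log\tanh\beta$ of $\tau$ on the unit circle is attained only at $\pm e_1,\pm e_2$.

**(I3)** Let $\Lambda$ be a fixed square, and consider the pure model in $L\Lambda$ with plus boundary condition. The profile satisfies a large deviation principle with speed $L$ and a rate function $I$ such that [6, 7]
$$\mathrm{Per}(u;\Lambda)\le I(u)\le\mathrm{Per}(u;\Lambda)+C|\partial\Lambda|.$$

## 3. The splitting strategy and the main results

### 3.1. Splitting of the kernel

For $h>0$ we write
$$\frac1{\kappa^2+|\xi|^2}=\frac{\cosh\kappa h-\cos h|\xi|}{(1+\cosh\kappa h)(\kappa^2+|\xi|^2)}+\frac{\cos^2(h|\xi|/2)}{\cosh^2(\kappa h/2)(\kappa^2+|\xi|^2)}.\tag{3.1}$$
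Two integrations by parts give
$$\int_0^h\cosh\kappa(h-s)\,\sin ts\,ds=\frac{t(\cosh\kappa h-\cos th)}{\kappa^2+t^2}.$$
Hence in $\mathbb R^3$ the first term of (3.1) is the Fourier transform of
$$a_\kappa(z)=\frac{\cosh\kappa(h-|z|)}{4\pi|z|\,(1+\cosh\kappa h)}\,\mathbf 1_{\{|z|<h\}}.$$
For $d<3$ we integrate out the superfluous coordinates.

Put $a=\int a_\kappa\,\varrho(d\kappa)$. Then $a$ is radial, positive on $\{|z|<h\}$ and zero elsewhere, and $\hat R:=\hat V-\hat a\ge0$. The mean of $|n_1|$ over the unit sphere of $\mathbb R^3$ is $1/2$. Thus, for every unit vector $n$,
$$2\int a(z)|z\cdot n|\,dz=\Theta(h):=\int\frac{2(\sinh\kappa h-\kappa h)}{\kappa^3(1+\cosh\kappa h)}\,\varrho(d\kappa).\tag{3.2}$$
Integrands at $\kappa=0$ are defined by continuity.

The function $\Theta$ increases continuously from $0$ to $2\int\kappa^{-3}\varrho(d\kappa)$. We assume
$$\tau_0:=\min_{|n|=1}\tau(n)<2\int\kappa^{-3}\varrho(d\kappa),\tag{3.3}$$
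and define $h$ and $e_*$ by
$$\Theta(h)=\tau_0,\qquad e_*=\int a=\int\kappa^{-2}\tanh^2(\kappa h/2)\,\varrho(d\kappa).\tag{3.4}$$
A *stripe pattern* with normal $n$ is a translate of $x\mapsto\operatorname{sgn}\sin(\pi\,x\cdot n/h)$.

### 3.2. Main results

**Theorem 3.1.** *Let $d\le3$ and let $\tau$ be a norm on $\mathbb R^d$. Let $\varrho$ be a measure on $[0,\infty)$ satisfying (3.3) and $\int(1+\kappa^2)^{-1}\varrho(d\kappa)<\infty$. Let $\mathbb T$ be any flat torus and $u:\mathbb T\to\{\pm1\}$, with mean zero if $\hat V(0)=\infty$. Then*
$$E(u)\ge e_*|\mathbb T|.$$
*Equality holds if and only if $u$ is a stripe pattern whose normal satisfies $\tau(n)=\tau_0$.*

Return to $d=2$ and the Ising surface tension. Let $\mathcal S_i$ be the set of stripe patterns with normal $e_i$.

**Theorem 3.2.** *Let $\beta>\beta_c$. Let $\varrho$ be a finite measure with compact support in $(0,\infty)$ satisfying (3.3). For all $R,\delta>0$ there are $L_0,\epsilon_0>0$ with the following property. Let $L\ge L_0$, and let $J$ have the symmetries of the square lattice and satisfy*
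$$\sum_z\big(1+|z|/L\big)\,|J(z)-J_L(z)|\le\epsilon_0/L.\tag{3.5}$$
*Then for every ergodic translation-invariant Gibbs state $\mu$ of (2.1) there is $i\in\{1,2\}$ such that*
$$\mu\Big(\inf_{u\in\mathcal S_i}\|\bar\sigma-u\|_{B(0,R)}<\delta\Big)\ge1-\delta.\tag{3.6}$$

For $R\ge2h$ and small $\delta$, the two events in (3.6) are disjoint. Rotation by $\pi/2$ exchanges them. Hence there are at least two ergodic Gibbs states, and none is invariant under this rotation.

**Remark 3.1.** The order asserted is orientational. The position of the stripes may drift over large distances, and no translational order is claimed. Theorem 3.2 does not cover the unscreened kernel or $d=3$.

*Outline of the proof.* The splitting writes $E-e_*|\mathbb T|$ as a sum of nonnegative terms. A local form of this identity shows that a wall between two orientations has a positive cost per unit length. Two patterns of the same orientation, on the other hand, can be joined across a corridor of width $k$ at cost $O(k^{-1}\log k)$ per unit length.

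Given a Gibbs state, we remove its large walls. We then join the remaining regions of each orientation to an independent sample of the best ordered state. Minimality of the free energy forces the energy of the removed walls to be balanced by their entropy. This is possible only if they are exponentially rare.

## 4. Examples

**Ohta–Kawasaki energy.** Take $\tau(n)=|n|$ and $\hat V=\lambda|\xi|^{-2}$. Then $\Theta(h)=\lambda h^3/6$. In dimensions $d\le3$, every mean-zero configuration on every torus has energy density at least $3/(2h)$, where $h=(6/\lambda)^{1/3}$. On a torus that accommodates lamellae of width $h$, they are the only minimizers.

**Riesz kernels and magnetic films.** The kernels $|\xi|^{-s}$, $0<s<2$, have the form (2.2). So does the magnetostatic kernel of a perpendicularly magnetized film of thickness $t$ [19]:
$$\frac{1-e^{-t|\xi|}}{t|\xi|}=\frac2{\pi t}\int_0^\infty\frac{1-\cos\kappa t}{\kappa^2+|\xi|^2}\,d\kappa.$$
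In both cases the right side of (3.3) is infinite, so stripes are optimal for every wall energy.

**Ising model with screened repulsion.** Take $\hat V=\lambda/(1+|\xi|^2)$. Theorem 3.2 applies when $\lambda>\tau_0/2$. The stripes have width $hL$, where
$$2\lambda(\sinh h-h)=\tau_0(1+\cosh h).$$
By (3.5), $V$ may be replaced by a smooth, compactly supported radial approximation. The model then has finite range.

## 5. Proofs

### 5.1. Proof of Theorem 3.1

We may assume that $u$ has finite perimeter. Define
$$\mathfrak v(x)=\int a(z)\,\big|u(x+\tfrac z2)-u(x-\tfrac z2)\big|\,dz,$$
$$\mathfrak d(x)=\int a(z)\,\mathrm{Var}\big(u;[x-\tfrac z2,x+\tfrac z2]\big)\,dz-\mathfrak v(x),$$
where $\mathrm{Var}$ is the total variation along a segment. Clearly $\mathfrak d\ge0$. The slicing formula for functions of bounded variation gives, for $\zeta\ge0$,
$$\int\zeta\,(\mathfrak d+\mathfrak v)=2\int P_u(dp)\int a(z)\,|z\cdot n(p)|\int_{-1/2}^{1/2}\zeta(p+tz)\,dt\,dz.\tag{5.1}$$
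For $\zeta=1$ the right side is $\tau_0P_u(\mathbb T)$, by (3.2) and (3.4).

Since $u(x)u(x')=1-|u(x)-u(x')|$, we have $\int u\,(a*u)=e_*|\mathbb T|-\int\mathfrak v$. Therefore
$$E(u)-e_*|\mathbb T|=\int(\tau(n)-\tau_0)\,dP_u+\int\mathfrak d+|\mathbb T|\sum_\xi\hat R(\xi)|\hat u(\xi)|^2.\tag{5.2}$$
All three terms are nonnegative. They vanish on the stripe patterns in the statement, because the jumps are $h$ apart and the frequencies are odd multiples of $\pi n/h$.

Conversely, suppose $\mathfrak d=0$. In any ball of diameter $h$, the function $u$ is then monotone along almost every line. Suppose two density points of $\{u=1\}$ lie in this ball. Then most segments joining their small neighborhoods lie in $\{u=1\}$, so every point between them is a density point. The same holds for $\{u=-1\}$.

The two phases are thus disjoint convex sets that fill the ball up to a null set. Hence $u$ is constant there or jumps across one hyperplane. Globally, the jump set consists of disjoint, hence parallel, hyperplanes at distance at least $h$ from each other.

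If the last term of (5.2) also vanishes, then $\cos(h|D|/2)u=0$, where $|D|=\sqrt{-\Delta}$. For a function of $x\cdot n$ this says $u(x+hn)=-u(x)$. So $u$ is a stripe pattern, and the first term of (5.2) gives $\tau(n)=\tau_0$. ∎

### 5.2. Local form of the coarse-grained energy

From now on we are in the setting of Theorem 3.2. Changing the unit of length preserves the form (2.2), so we assume $h=1/2$. We write $\mathsf s(t)=\operatorname{sgn}\sin2\pi t$.

The proof uses parameters chosen in the order
$$\gamma,\quad k,\quad\eta,\quad K,\quad\varsigma,\quad\epsilon,\quad(w,r,r'),\quad L,\quad\epsilon_0.$$
The Greek ones are small. The Latin ones are large integers, with $K$ an even multiple of $k$. Constants $c,C$ depend only on $\beta$ and $V$.

We write $o_\eta(1)$ for a quantity that tends to zero with $\eta$ at fixed $k$. We write $o_*(1)$ for one that can be made arbitrarily small by the choices made after $K$.

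We assume that $r$ divides $L$. This is no loss, because changing $L$ by at most $r$ changes the left side of (3.5) by $o(1/L)$.

Put $\phi_\kappa=\cos(h|D|/2)(\kappa^2-\Delta)^{-1}u$, and define
$$\mathfrak q(u)=\int\frac{\kappa^2\phi_\kappa^2+|\nabla\phi_\kappa|^2}{\cosh^2(\kappa h/2)}\,\varrho(d\kappa),$$
$$\ell(u)(x)=\int a(z)\,u(x-\tfrac z2)u(x+\tfrac z2)\,dz+\mathfrak q(u)(x).$$
By (3.1), $\int\ell(u)=\int u\,(V*u)$ on a torus.

The operator $\cos(h|D|/2)$ is a contraction of $L^2$. It has range $h/2$, by finite propagation for the wave equation. The kernel of $(\kappa^2-\Delta)^{-1}$ and its gradient are integrable with exponential tails. Consequently $u\mapsto\int_W\ell(u)$ and $u\mapsto\int_W\mathfrak q(u)$ are continuous on $\mathcal U$ for bounded $W$. Moreover, with $\|u\|_*=\sup_xe^{-c|x|}|u(x)|$,
$$\int_{[0,1]^2}|\ell(u)-\ell(u')|\le C\big(\|u\|_*+\|u'\|_*\big)\|u-u'\|_*.\tag{5.3}$$

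The *excess* of $u$ is the nonnegative measure
$$\mathcal X_u=(\tau(n)-\tau_0)P_u+(\mathfrak d+\mathfrak q)\,dx.$$
Write $B_s=B(0,s)$.

**Lemma 5.1.** *For all $R,\eta>0$ there are $R',b>0$ with the following property. Suppose $u\in\mathcal U$ has $\mathrm{Per}(u;B_{R'+1})<\infty$ and $\mathcal X_u(B_{R'})\le b$. Then $\|u-u'\|_{B_R}<\eta$ for some $u'\in\mathcal S_1\cup\mathcal S_2$.*

*Proof.* Otherwise there are counterexamples $u_j$ with $\mathcal X_{u_j}(B_j)\to0$. By (5.1),
$$\tau_0P_{u_j}(B_s)\le\int_{B_{s+1}}(\mathfrak d+\mathfrak v)(u_j).$$
Since $\mathfrak v\le2e_*$, a subsequence converges in $L^1_{\rm loc}$ to some $u$.

The variation is lower semicontinuous, while $\mathfrak v$ and $\mathfrak q$ pass to the limit. So $\mathfrak d(u)=\mathfrak q(u)=0$. The argument of Section 5.1 shows that $u$ is a stripe pattern, with some normal $n$. Furthermore,
$$\tau(n)P_u(B_s)\le\liminf_j\tau_0P_{u_j}(B_s)\le\int_{B_{s+1}}\mathfrak v(u)\le\tau_0P_u(B_{s+2}).$$
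Letting $s\to\infty$ gives $\tau(n)=\tau_0$. By (I2), $u\in\mathcal S_1\cup\mathcal S_2$, a contradiction. ∎

Let $\eta_0$ be half the distance between $\mathcal S_1$ and $\mathcal S_2$ in $\|\cdot\|_{B_1}$, and take $\eta<\eta_0$. For a profile $u$, define
$$T_i=\Big\{x:\inf_{u'\in\mathcal S_i}\|u-u'\|_{B(x,2)}<\eta_0\Big\},\qquad Z_i=\Big\{x:\inf_{u'\in\mathcal S_i}\|u-u'\|_{B(x,5k)}\ge\eta\Big\}.$$
Put $T_0=(T_1\cup T_2)^c$ and $Z=Z_1\cap Z_2$. Note that $Z_i^c\subset T_i$ and $\operatorname{dist}(T_1,T_2)\ge1$.

Apply the Sobolev–Poincaré inequality to $\min(1,\operatorname{dist}(\cdot,T_1))$, whose gradient vanishes almost everywhere off $T_0$. For every square $W$ this gives
$$\min_{i=1,2}|T_i\cap W|\le C|T_0\cap W|^2.\tag{5.4}$$

**Lemma 5.2.** *There are $c_0>0$, depending only on $\beta,V$, and $c_1=c_1(k,\eta)>0$ such that the following holds for large $K$. Let $Q$ be a square of side $K$, and put*
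$$N(Q)=c_0|T_0\cap Q|+c_1|Z\cap Q|.$$
*There is a continuous function $\Phi\le\mathrm{Per}(\cdot\,;Q)$ on $\mathcal U$, depending only on $u|_Q$, such that for all $u\in\mathcal U$*
$$\frac1{K^2}\int_{[-K/2,K/2]^2}\Big[\Phi\big(u(\cdot+y)\big)+\int_{Q+y}\ell(u)\Big]dy\ge e_*K^2+N(Q)-C.\tag{5.5}$$

*Proof.* Center $Q$ at $0$, and first take $\mathrm{Per}(\cdot\,;Q)$ in place of $\Phi$. If the left side is finite, it equals $\int\zeta\,\tau(n)\,dP_u+\int\zeta\,\ell$, where
$$\zeta(x)=(1-|x_1|/K)_+(1-|x_2|/K)_+.$$
Put $\zeta'=(\zeta-\frac1{4K^2})\mathbf 1_{[-K+1,K-1]^2}$. Then $0\le\zeta'\le\zeta$ and $\int(\zeta-\zeta')\le C$.

Consider a segment $\{p+tz:|t|\le\frac12\}$, $|z|\le\frac12$, that meets the support of $\zeta'$. Along it we have $\zeta\ge\frac1{4K^2}$, and the second derivative of $\zeta$ in $t$ is at most $\frac1{4K^2}$. Hence $\int_{-1/2}^{1/2}\zeta'(p+tz)\,dt\le\zeta(p)$. By (5.1),
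$$\tau_0\int\zeta\,dP_u\ge\int\zeta'(\mathfrak d+\mathfrak v).$$
Since $\ell=e_*-\mathfrak v+\mathfrak q$ wherever $u=\pm1$ nearby, the left side of (5.5) is at least
$$e_*K^2+\int\zeta'\,d\mathcal X_u-C.$$
We have $\zeta'\ge1/20$ on $\frac32Q$. Lemma 5.1 and Fubini's theorem therefore give $\int\zeta'\,d\mathcal X_u\ge N(Q)$ for suitable $c_0,c_1$.

Finally, $\mathrm{Per}(\cdot\,;Q)$ is an increasing limit of continuous functions $\Phi_j$, and $N(Q)$ is upper semicontinuous in $u$. The sets on which (5.5) holds strictly for $\Phi_j$, with $C+1$ in place of $C$, are open and increase to $\mathcal U$. By compactness, one of them is all of $\mathcal U$. ∎

**Lemma 5.3.** *Let $\varphi=x_i-g$, with $|\nabla g|\le C/k$ and $|\nabla^2g|\le C/k^2$. Put $v_t=\mathsf s(\varphi+t)$. For every square $Q$ of side $k$,*
$$\int_0^1\Big[\mathrm{Per}(v_t;Q)+\int_Q\ell(v_t)\Big]dt\le e_*k^2+C\log k.$$

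*Proof.* By the coarea formula, the perimeter term is $2\int_Q\tau(\nabla\varphi)$.

Write $\mathsf s(t)=\sum_jb_je^{2\pi\mathrm ijt}$, where $|b_j|\le C/|j|$. Extend $\ell$ as a Hermitian form. Averaging $\ell(v_t)$ over $t$ gives $\sum_j|b_j|^2\ell(e^{2\pi\mathrm ij\varphi})$.

On each unit square, replace $\varphi$ by its linearization. By (5.3), the error is at most
$$C\sum_jj^{-2}\min(1,|j|/k^2)\le Ck^{-2}\log k.$$
The total is thus at most $\int_Qe(\nabla\varphi)+C\log k$, where
$$e(p)=2\tau(p)+\sum_j|b_j|^2\hat V(2\pi jp).$$
This function is $C^2$ near $e_i$. By Theorem 3.1 it attains its minimum $e_*$ there. Hence $e(\nabla\varphi)\le e_*+Ck^{-2}$. ∎

### 5.3. Decoupling of the short-range interaction

We now change variables so that cutting the system inside a pure phase is almost free.

Partition the lattice into *blocks* of side $r$. Along the common side of two adjacent blocks, remove a rectangle that extends $w$ sites into each block and stops $w+1$ sites short of both corners. Distinct rectangles are not adjacent. What remains of a block is its *core*. Let $p^\pm$ be the law of a core under $\mu^\pm$.

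Summing the pure model over the rectangle between $B$ and $B'$, and including the direct bonds between their cores, gives an effective interaction $\psi_{BB'}$ between these cores. It is invariant under the global spin flip. We fix its additive constant by $\mu^\pm(\psi_{BB'})=0$.

The function $\psi_{BB'}$ depends on the spins along the two long sides of the rectangle and on $O(w)$ others. Each spin changes it by at most $C$. So $|\psi_{BB'}|\le Cr$.

Under $\mu^+$, compare the law of one long side with its conditional law given the other. Both are stochastically dominated by the law with a plus wall at distance $2w$, whose magnetization tends to $m$ as $w\to\infty$. They can therefore be coupled with an expected number of disagreements that is an arbitrarily small fraction of $r$. Choosing $w$ large, and then $r\ge w/\epsilon$, we obtain
$$\big|(p^s\otimes p^s)(\psi_{BB'})\big|\le\epsilon r,\qquad s=\pm.\tag{5.6}$$

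Let $X_B$ consist of the core of $B$ and two auxiliary variables in $[0,1]$. These are used to sample the rectangles to the right of and above $B$ from their conditional laws in the pure model. Thus $\sigma$ is a local function of $X$.

Let $\pi$ be the product measure under which the cores have the free Ising law and the auxiliary variables are uniform. The pure model corresponds to the law proportional to $e^{-\sum\psi}\pi$. Any law of $\sigma$ lifts to a law of $X$ with the same relative entropy with respect to the pure model. The cores determine $\bar\sigma$ up to $C\epsilon$ per unit area in $L^1$.

Regions are unions of blocks, and lengths are measured in units of $L$. Let $f_0$ be the free energy per block of the model $e^{-\sum\psi}\pi$. For a law $\nu$ and a region $A$, define
$$F_\nu(A)=\frac1L\Big[\mathcal R(\nu_A\,|\,\pi_A)+\sum_{B\sim B'\subset A}\nu(\psi_{BB'})-f_0\cdot\#\{B\subset A\}\Big],$$
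where $\mathcal R$ is relative entropy. The *seam term* of a cut is $L^{-1}\sum\nu(\psi_{BB'})$, summed over the pairs that the cut separates. It is at most $C$ per unit length in absolute value.

Since $\pi$ is a product measure, the following standard properties hold.

**(F1)** For a partition of $A$, $F_\nu(A)$ is at least the sum of the $F_\nu$ of the parts plus the seam term. Equality holds if the parts are independent.

**(F2)** $F_\nu(A)$ is convex in $\nu$. Conditioning on a discrete variable of entropy $H$ raises it on average by at most $H/L$.

**(F3)** If $\nu$ is invariant under block translations of a torus $\mathbb T$, then
$$\mathcal R(\nu_A|\pi_A)\le\frac{|A|}{|\mathbb T|}\,\mathcal R(\nu|\pi).$$
This is Shearer's inequality [11], applied to all translates of $A$.

**(F4)** For a rectangle $\Lambda$, $F_\nu(\Lambda)$ equals $L^{-1}$ times the relative entropy with respect to the law proportional to $e^{-\sum\psi}\pi_\Lambda$, up to $C_w|\partial\Lambda|$. This law differs from the pure model with plus boundary condition only by a boundary term. It therefore obeys the bounds in (I3), with errors $C_w|\partial\Lambda|$.

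Let $y'$ be uniform among the block translations in an $r'\times r'$ array. Consider the cores in the $3\times3$ blocks around $B+y'$, and their empirical distribution as $y'$ varies. We give $B$ the *label* $s=\pm1$ if this distribution is within $\epsilon$ in total variation of the corresponding law under $\mu^s$. Otherwise $B$ has label $0$.

By the ergodic theorem, we can choose $r'$ so that label $0$ has $\mu^\pm$-probability less than $\epsilon/2$. A unit square is *regular* if at most a fraction $\epsilon$ of its blocks have label $0$. We record three consequences.

**(R1)** A unit square is irregular with probability at most $e^{-cL^2}$, conditionally on everything outside the surrounding $3\times3$ square. For the pure model this is (I1). It also holds for (2.1), since $J$ changes these conditional probabilities by at most a factor $e^{CL}$.

**(R2)** If $B$ has a nonzero label, the $y'$-average of $\psi$ on each side of $B+y'$ is $O(\epsilon r)$.

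**(R3)** On a regular square, the field of labels is weakly $o_*(1)$-close to $\bar\sigma$. If $\bar\sigma$ is in turn weakly close to a $\pm1$-valued function $v$ from an $L^1$-compact family, then the labels agree with $v$ outside a set of small area.

**Lemma 5.4.** *Let $Q$ and $\Phi$ be as in Lemma 5.2. Let $b$ be the length of $\partial Q$ occupied by boundary blocks of $Q$ with label $0$. For every law $\nu$,*
$$\mathbb E_{y'}F_\nu(Q+y')\ge\nu\big(\Phi(\bar\sigma)\big)-C\nu(b)-o_*(1).$$

*Proof.* Condition on the labels of the boundary blocks. By (F2), this costs at most $CK/r$. Let $\nu'$ be the conditional law of the configuration on $Q+y'$, translated back to $Q$ and averaged over $y'$. By convexity it suffices to bound $F_{\nu'}(Q)$ from below. Under $\nu'$, a boundary core with label $s\ne0$ has law within $\epsilon$ of $p^s$.

Tile a square $\Lambda$ by $n^2$ independent copies of $\nu'$, reflected across their common sides. Call the resulting law $\lambda$. Facing blocks have the same label, so (F1) and (5.6) give
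$$F_\lambda(\Lambda)\le n^2\big[F_{\nu'}(Q)+C(\epsilon K+b)\big].$$

Let $\Phi_1,\dots,\Phi_{n^2}$ be the reflected copies of $\Phi$. Their sum is continuous and at most $\mathrm{Per}(\cdot\,;\Lambda)$. The entropy inequality, (F4) and Varadhan's lemma give, for large $L$,
$$F_\lambda(\Lambda)\ge\sum_j\lambda(\Phi_j)-C_wnK.$$
By uniform continuity, $\lambda(\Phi_j)=\nu'(\Phi)+o_*(1)$. Take $n$ large and average over the labels. The shift $y'$ has length $O(1/L)$ and changes $\Phi$ by $o_*(1)$. ∎

**Lemma 5.5.** *Let $Q$ be a square of side $k$. Let $v=\mathsf s(x_i-g)$, with $g$ as in Lemma 5.3. There is a law $\lambda_v$ on $Q$ such that, uniformly in $v$:*

1. *$F_{\lambda_v}(Q)\le\mathrm{Per}(v;Q)+\varsigma$;*
2. *$\|\bar\sigma-v\|_Q\le\varsigma$ almost surely;*
3. *the core of each boundary block $B$ at distance at least $\varsigma$ from the jumps of $v$ has law within $\varsigma$ of $p^{v(B)}$.*

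*Proof.* Extend $v$ by reflections to $\tilde v$ on a square $\Lambda$ made of $n^2$ copies $Q_j$ of $Q$. Condition the law in (F4) on a very small weak ball around $\tilde v$, and call the result $\lambda$. For large $L$,
$$F_\lambda(\Lambda)\le n^2\,\mathrm{Per}(v;Q)+C_wnk.$$
This is uniform in $v$, because the family is $L^1$-compact and the perimeter is lower semicontinuous. The conditioning event has probability $e^{-O(L)}$. By (R1), all unit squares away from $\partial\Lambda$ are therefore regular with probability tending to one.

Let $s$ be a uniform block translation in $[0,\varsigma']^2$, where $\varsigma'\ll\varsigma$ is fixed before $\epsilon$. Cut $\Lambda$ into the squares $Q_j+s$ that it contains and a boundary frame. The frame contributes at least $-C_wnk$, by (F4). By (R2), the seam terms average to $o_*(1)$ per square, apart from $Cnk$ near $\partial\Lambda$. Thus (F1) bounds the mean of $F_\lambda(Q_j+s)$ by
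$$\mathrm{Per}(v;Q)+C_wk/n+o_*(1).$$

Let $\lambda_v$ be the law on a uniformly chosen $Q_j+s$, mapped back to $Q$. For large $n$, convexity gives statement 1. Statement 2 follows from the conditioning and the smallness of $\varsigma'$. For statement 3, the shifted block ranges over a small square on which $\tilde v$ is constant. By (R3), almost all labels there equal this constant. ∎

### 5.4. Contours

Partition the plane into *cells*, squares of side $K$. Let $\hat Q$ be the union of the cell $Q$ and its eight neighbors. We call $Q$ *bad* if
$$|T_0\cap\hat Q|\ge\gamma K\qquad\text{or}\qquad|Z\cap\hat Q|\ge K^{3/2}.$$
For large $K$, a bad cell satisfies
$$\sum_{Q'\subset\hat Q}N(Q')\ge c_0\gamma K.\tag{5.7}$$
Any other cell is *good*. By (5.4), a good cell has a *type* $i$ for which
$$|Z_i\cap\hat Q|\le(C\gamma^2+K^{-1/2})K^2.\tag{5.8}$$
Touching good cells have the same type, since their sets $\hat Q$ overlap in area at least $4K^2$.

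Mark all cells that are bad or touch a bad cell. A *contour* is a component of the marked cells, where cells sharing a corner count as connected. Its *size* is the side, counted in cells, of the smallest square containing it. A contour of size $n$ has at least $n$ cells, and covers or surrounds at most $n^2$.

**Proposition 5.6.** *Let $\mu$ be a Gibbs state of (2.1) that is invariant under translations and under rotation by $\pi/2$. Let $\rho_n$ be the probability that a given cell belongs to a contour of size at least $n$. With the parameters chosen as above, $\rho_n\le e^{-Ln}$ for all $n\ge1$.*

### 5.5. Proof of Proposition 5.6

Restrict $\mu$ to a square of $M$ cells and regard this square as a torus $\mathbb T$. We let $M\to\infty$ last, at fixed $n$. Effects of the edge of the square are included in terms $o(M)$.

The full free energy of a region is
$$\mathcal F_\nu(A)=F_\nu(A)+\nu\Big(\int_A\ell(\bar\sigma)+\frac1L\sum_{x\in LA}\sum_{x'}(J-J_L)(x-x')\sigma_x\sigma_{x'}\Big).$$
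By (3.5), the last sum contributes at most $\epsilon_0|A|$. It changes by at most $C\epsilon_0|\partial A|$ when the spins outside $A$ are changed. It is thus always absorbed in the terms $o_*(1)$ below.

Put $\theta=\gamma^{3/2}$. Call a law *$i$-ordered* if the expected area of $Z_i$ is at most $\theta|\mathbb T|$. Let $f|\mathbb T|$ be the minimum of $\mathcal F_\nu(\mathbb T)$ over $i$-ordered laws. By symmetry it does not depend on $i$. By convexity there is a minimizer $\nu_i$ that is invariant under block translations.

Tile $\mathbb T$ with independent copies of $\lambda_v$, for $v=\mathsf s(x_i-\frac14)$. This law is $i$-ordered. Lemma 5.5 and (5.6) give $f\le e_*+o_*(1)$. The Gibbs variational principle then yields
$$\mathcal F_\mu(\mathbb T)\le f|\mathbb T|+o(M),\qquad f\le e_*+K^{-2}.\tag{5.9}$$

The relative entropy of $\nu_i$ with respect to the pure model is at most $CL|\mathbb T|$. By (R1) and the entropy inequality, a unit square is therefore irregular under $\nu_i$ with probability $o_*(1)$.

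All cuts below are shifted by an independent random vector
$$y=y^0+[t]+y'.$$
Here $y^0$ is uniform among the integer points of $[-K/2,K/2)^2$, and $t$ is uniform in $[0,1)^2$. The vector $[t]$ is $t$ rounded down to a block translation, and $y'$ is as in Section 5.3.

**Step 1. A lower bound.** Let $\Gamma=(G,A_1,A_2)$ be any partition of the cells that is a function of $\sigma$. Let $H$ be its entropy and $g$ the number of cells in $G$. Write $\mathcal F(A_i)$ for the mean of $\mathcal F_{\mu(\cdot|\Gamma)}(A_i+y)$. We claim that
$$\mathcal F_\mu(\mathbb T)+\frac{2H}L\ge\mathcal F(A_1)+\mathcal F(A_2)+\mathbb E\sum_{Q\subset G}\big(e_*K^2+N(Q)-C\big)-o(M).\tag{5.10}$$

Let $\mathrm{Irr}$ be the number of irregular unit squares within distance $2K$ of $G$. By (R1) and Hölder's inequality, the number $I$ of irregular squares in a deterministic region $W$ satisfies $\mu(e^{L^{3/2}I})\le e^{|W|}$. Apply the entropy inequality to $\mu(\cdot|\Gamma)$ and average. This gives
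$$\mathbb E\,\mathrm{Irr}\le L^{-3/2}\big(H+CK^2\,\mathbb Eg\big)+o(M).\tag{5.11}$$

Now condition on $\Gamma$, at a cost $H/L$. Cut the torus into $A_1+y$, $A_2+y$ and the individual cells $Q+y$ with $Q\subset G$, and use (F1). To each of these cells apply Lemma 5.4, and then Lemma 5.2. The average over $y^0+[t]$ is a Riemann sum for the integral in (5.5).

The cut lines are spread uniformly by the shift. By (R2), the seam terms and the lengths $b$ therefore contribute at most $o_*(1)\,g+C\,\mathrm{Irr}$ on average. Together with (5.11), this proves (5.10).

Taking $G=\mathbb T$ in (5.10) and using (5.9) gives $\mathbb EN(Q)\le C$. With (5.7), we obtain
$$f\ge e_*-CK^{-2}-o(M)/M,\qquad\rho_1\le\frac C{\gamma K}.\tag{5.12}$$

**Step 2. The induction.** Fix $n\ge1$ and assume that $\rho_j\le e^{-Lj}$ for $j<n$. Let $G$ be the union of the contours of size at least $n$. Call the other contours *small*.

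A small contour cannot surround a cell of $G$. Its exterior boundary is a connected set of unmarked cells, and so has a single type. Assign to each cell outside $G$ the type of the exterior boundary of the outermost small contour that covers or surrounds it. If there is no such contour, assign the cell its own type. Let $A_i$ be the set of cells assigned type $i$.

The sets $A_1$ and $A_2$ do not touch. Each cell of $A_i$ that touches $G$ is good of type $i$. The expected fraction of cells covered or surrounded by small contours is at most
$$\sum_{j<n}j^2\rho_j=o_*(1).\tag{5.13}$$
Rotation symmetry gives $\mathbb E|A_1|=\mathbb E|A_2|$. By (5.12), both are at least $0.4|\mathbb T|$.

Every cell of $G$ lies in $\hat Q$ for some bad cell $Q$ with $\hat Q\subset G$. By (5.7),
$$\sum_{Q\subset G}N(Q)\ge c\gamma Kg.\tag{5.14}$$

**Step 3. An ordered comparison state.** Fix $i$. Subdivide $G$ into squares of side $k$, and let the *corridor* consist of those that touch $A_i$. There are at most $CgK/k$ of them. Let $A'$ be the complement of $A_i$ and the corridor.

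Choose a smooth function $\chi$ that is $0$ within sup-distance $k/3$ of $A_i$ and $1$ beyond sup-distance $2k/3$. We can arrange that $|\nabla\chi|\le C/k$ and $|\nabla^2\chi|\le C/k^2$.

Let $X'\sim\nu_i$ be independent of everything else, with spins $\sigma'$. For a corridor square $Q$, inspect the unit square at the lower left corner of $Q+y^0$. If it contains a point $x\notin Z_i(\bar\sigma)$, choose $\alpha_Q$ so that
$$\|\bar\sigma-\mathsf s(x_i-\alpha_Q)\|_{B(x,5k)}<\eta,$$
where $\mathsf s(x_i-\alpha_Q)$ denotes the stripe pattern with phase $\alpha_Q$. Otherwise put $\alpha_Q=0$ and say that $Q$ *fails*. Define $\alpha'_Q$ in the same way from $\sigma'$. Again $Q$ fails if there is no such point.

Let $\vartheta$ be an independent uniform variable in $[0,1]$. Let $\delta_Q\in[\vartheta-1,\vartheta)$ be congruent to $\alpha'_Q-\alpha_Q$ modulo $1$. Put
$$v_Q(x)=\mathsf s\big(x_i+y_i^0+t_i-\alpha_Q-\delta_Q\chi(x)\big).$$

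The comparison configuration is defined as follows:

- on $A_i+y$ it equals $X$;
- on $A'+y$ it equals $X'$;
- on each $Q+y$ it is an independent sample of $\lambda_{v_Q}$, translated by $y$.

This law is $i$-ordered. Indeed, at distance more than $6k$ from the corridor, $Z_i$ is the same as for the original configurations. The region $A'+y$ contributes at most $\theta\,\mathbb E|A'|\le0.6\,\theta|\mathbb T|$ to its expected area. By (5.8), (5.12) and (5.13), everything else contributes at most
$$\Big(C\gamma^2+K^{-1/2}+\frac C{\gamma K}+o_*(1)\Big)|\mathbb T|+o(M)\le0.4\,\theta|\mathbb T|.$$

The free energy of this law is therefore at least $f|\mathbb T|$. Convexity and the chain rule for relative entropy give
$$f|\mathbb T|\le\mathcal F(A_i)+\mathbb E\,\mathcal F_{\nu_i}(A'+y)+\mathbb E\sum_Q\Big[F_{\lambda_{v_Q}}(Q)+\int_Q\ell(v_Q)\Big]+\mathbb E\,\mathcal E.\tag{5.15}$$
The error $\mathcal E$ has two parts. One consists of the seam terms on the sides of the corridor squares. The other is the change in $\int\ell$ when the profile $\bar\sigma$, $\bar\sigma'$ or $v_Q$ belonging to each region is replaced by the comparison profile.

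By (F3), translation invariance and (R2),
$$\mathbb E\,\mathcal F_{\nu_i}(A'+y)\le f\,\mathbb E|A'|+o_*(1)\,\mathbb Eg.$$
Neither $\alpha_Q$ nor $\delta_Q$ depends on $t$. By Lemmas 5.3 and 5.5, the average over $t$ of each bracket in (5.15) is thus at most $e_*k^2+C\log k$.

**Step 4. The gluing error.** Charge each seam to a corridor square that it borders. Charge each unit square to a corridor square bordering the nearest seam.

By (5.3), a unit square at distance $s$ from the seams changes $\int\ell$ by at most $Ce^{-cs}$. Inside the corridor there is an additional $o_*(1)$, by Lemma 5.5(2). Hence every corridor square is charged at most $Ck$.

Call $Q$ *matched* if the following three conditions hold:

- neither $Q$ nor a corridor square touching it fails;
- all unit squares within distance $10k$ of $Q+y^0$ are regular, for both $\sigma$ and $\sigma'$;
- the numbers $\delta_{Q'}$ of the touching corridor squares differ from $\delta_Q$ by less than $1/2$.

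The approximation discs of touching squares overlap. Under the first condition, their phases $\alpha$, and likewise $\alpha'$, therefore agree modulo $1$ up to $o_\eta(1)$. The third condition then fails with $\vartheta$-probability $o_\eta(1)$. When it holds, the numbers $\delta_{Q'}$ also agree up to $o_\eta(1)$.

Each corridor square touches a good cell of type $i$. By (5.8) and the average over $y^0$, it fails because of $\sigma$ with probability at most $C\gamma^2+K^{-1/2}$. It fails because of $\sigma'$ with probability at most $\theta$. The unmatched squares therefore contribute at most
$$CK\big(\theta+o_\eta(1)\big)\mathbb Eg+C_k\,\mathbb E\,\mathrm{Irr}.$$

Now let $Q$ be matched. Up to the shift, the comparison profile is weakly close to $v_Q$ within distance $k/4$ of $Q$. In this neighborhood it is also weakly close to $\bar\sigma$ where $\chi=0$, and to $\bar\sigma'$ where $\chi=1$. By continuity of $\ell$ and (5.3), the change in $\int\ell$ charged to $Q$ is at most
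$$o_\eta(1)+o_*(1)+Ck^2e^{-ck}.$$

It remains to estimate the seams of a matched square. Condition on everything except $y'$ and the corridor samples. The two cores facing each other across a seam are then independent.

A core from the corridor has law close to $p^s$, where $s$ is the local value of the corresponding $v_Q$. This holds by Lemma 5.5(3), except near the jumps. A core from $X$ or $X'$ has the empirical law that defines its label. By (R3), this label equals the value of the approximating stripe pattern outside a set of small area.

After averaging over $t$, the two laws are therefore close to the same $p^s$ on all but a length $o_\eta(1)+o_*(1)$ of the seam. By (5.6), the seam term is $o_\eta(1)+o_*(1)$.

Insert these bounds in (5.15). The corridor has area at most $K^2g$, and $e_*-f\le CK^{-2}+o(M)/M$ by (5.12). Choosing $\eta$ small, we obtain
$$f\,\mathbb E|A_i|\le\mathcal F(A_i)+CK\Big(\theta+\frac{\log k}k+\frac1K\Big)\mathbb Eg+C_k\,\mathbb E\,\mathrm{Irr}+o(M).\tag{5.16}$$

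**Step 5. Energy against entropy.** Add (5.16) for $i=1,2$, and combine the result with (5.9), (5.10), (5.11) and (5.14). The volume terms cancel up to $C\,\mathbb Eg$, leaving
$$K\Big(c\gamma-C\gamma^{3/2}-C\frac{\log k}k-\frac CK\Big)\mathbb Eg\le\frac{3H}L+o(M).$$
By the order in which the parameters were chosen, the bracket is at least $c\gamma/2$.

Each component of $G$ has at least $n$ cells, so there are at most $g/n$ components. For given $g$, the number of possible sets $G$ is therefore at most $C^g(eMn/g)^{g/n}$. The partition $\Gamma$ is determined by $G$ and the types of the cells touching it, or by one bit if $G$ is empty.

We have $\mathbb Eg/M\to\rho_n$. By concavity,
$$\limsup_{M\to\infty}\frac HM\le C\rho_n+\frac{\rho_n}n\log\frac{en}{\rho_n}.$$
If $\rho_n>0$, it follows that
$$c\gamma KL\le C+\frac1n\log\frac{en}{\rho_n}.$$
For $K$ large, this gives $\rho_n\le e^{-Ln}$ and closes the induction. ∎

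### 5.6. Proof of Theorem 3.2

Choose $\gamma$ with $\theta\le\delta/2$, and take $k\ge R$ and $\eta\le\delta/2$. Let $\mu$ be an ergodic Gibbs state. Apply Proposition 5.6 to the average of its four rotations.

Almost surely all contours are finite. By the Borel–Cantelli lemma, only finitely many surround any cell. The cells that are neither covered nor surrounded by a contour therefore form a connected set of good cells, which has a single type $\iota(\sigma)$. The other cells have expected density at most $\sum_nn^2e^{-Ln}$.

By (5.8), the density of $Z_{\iota(\sigma)}$ is then at most $\theta$ with $\mu$-probability close to one. By ergodicity, the densities of $Z_1$ and $Z_2$ are $\mu$-almost surely constant. Hence one of them, say that of $Z_i$, is at most $\theta$.

Translation invariance now gives a point $x\in[0,1/L)^2$ with $\mu(x\in Z_i)\le\theta$. Moving the center of the disc from $x$ to $0$ changes the distance to $\mathcal S_i$ by $O(1/L)$. This proves (3.6). ∎
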